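\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,tikz-cd}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{claim*}{Claim}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{setting}[thm]{Setting}
\newtheorem*{notation*}{Notation}
\theoremstyle{remark}
\newtheorem*{obs*}{Remark}
\def\Chat{\widehat{\mathbb{C}}}
\def\CC{\mathbb{C}}
\def\DD{\mathbb{D}}
\def\J{\mathcal{J}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\setminus}{\smallsetminus}

\title[Rational maps with the same Julia set]{Rational maps with the same Julia set}
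\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that two rational maps with the same Julia set have the same measure of maximal entropy, unless this set is the sphere, a circle or an arc of a circle. This removes from a theorem of Levin and Przytycki the assumption that there are no parabolic points, Siegel disks or Herman rings. We also prove that local conformal maps between two such Julia sets are algebraic, provided that one of the two rational maps has no rotation domains. The proofs use the hyperbolic geometry of basins, of any connectivity, and compare the maps on a Siegel disk by means of their associated inner functions.
\end{abstract}
\maketitle

\section{Introduction}

Let $f\colon\Chat\to\Chat$ be a rational map of degree at least two. Its iterates split the sphere into the {\em Fatou set}, where they form a normal family, and the {\em Julia set} $\J(f)$. Every Fatou component is eventually periodic, and there are finitely many periodic ones. These are {\em basins} (attracting, possibly superattracting, or parabolic) or {\em rotation domains} (Siegel disks or Herman rings); see \cite{Mil06}. The Julia set is the support of the {\em measure of maximal entropy} $\mu_f$ \cite{Lyu83,FLM83}.

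How much of $f$ can be recovered from $\J(f)$? The question has its roots in the work of Fatou and Julia on commuting maps. For polynomials it was answered in \cite{BE87,Bea92,SS95}. There, $\mu_f$ is the harmonic measure of $\J(f)$ seen from infinity, so the set determines the measure. For rational maps this description is not available. In fact, the set does not determine the measure when it is {\em smooth}, by which we mean that it is the sphere, a circle or an arc of a circle.

Levin and Przytycki \cite{LP97} characterized, by a functional equation, the pairs of maps with a non-smooth Julia set and the same measure of maximal entropy; see also \cite{Ye15,Pak20}. They also proved that maps with the same non-smooth Julia set have the same measure, {\em provided that they have no parabolic points and no rotation domains}. Dinh \cite{Din00} treated some maps with parabolic points and no critical points in the Julia set. To our knowledge, the general case has remained open.

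In some steps we use a tool from the work of Ferreira and Jov\'e \cite{FJ25}, who study Fatou components of all types and connectivities at once. If $f(U)=U$ and $\pi\colon\DD\to U$ is a universal covering map, one considers the {\em associated inner function} $g$ given by the diagram
\[\begin{tikzcd}
\DD \arrow{r}{g} \arrow[swap]{d}{\pi}& \DD \arrow{d}{\pi} \\
U \arrow{r}{f}& U
\end{tikzcd}\]
and transfers information from $g$ to $\partial U$. The covering $\pi$ depends only on $U$, and hence only on the Julia set. Thus, all rational maps which preserve $\J(f)$ and $U$ act on the same disk, where they can be compared. We use $g$ for attracting basins, and this comparison for Siegel disks. We now state our first result.

\begin{maintheorem}{\bf (The Julia set determines the measure)}\label{thmA}
Let $f$ be a rational map whose Julia set $\J$ is not smooth, and let $h$ be a non-constant rational map with $h^{-1}(\J)=\J$. Then, \[h^*\mu_f=\deg(h)\,\mu_f.\]
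In particular, if $\deg h\geq2$ and $\J(h)=\J(f)$, then $\mu_h=\mu_f$.
\end{maintheorem}

Hence, the functional equation of \cite{LP97} characterizes the pairs of rational maps with the same non-smooth Julia set, with no further hypothesis.

The problem has a local version. Given compact sets $E_1,E_2\subset\Chat$, a {\em symmetry} from $E_1$ to $E_2$ is a non-constant holomorphic map $\sigma\colon\Omega\to\Chat$, defined on a domain $\Omega\subset\Chat$, such that
\[\sigma^{-1}(E_2)=E_1\cap\Omega\neq\emptyset.\]
Dujardin, Favre and Gauthier \cite{DFG23}, and Ji and Xie \cite{JX23}, gave conditions under which a symmetry between Julia sets is algebraic. These include preserving the class of the measure of maximal entropy, and non-uniform hyperbolicity of Collet--Eckmann type. We need neither.

\begin{maintheorem}{\bf (Local symmetries are algebraic)}\label{thmB}
Let $f_1,f_2$ be rational maps with non-smooth Julia sets, and let $\sigma\colon\Omega\to\Chat$ be a symmetry from $\J(f_1)$ to $\J(f_2)$. Assume that
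\begin{enumerate}[label={\normalfont(\alph*)}]
\item one of the two maps has no rotation domains; or
\item both maps are polynomials, and $\sigma$ sends points in the basin of infinity of $f_1$ to points in the basin of infinity of $f_2$.
\end{enumerate}
Then, $\sigma^*\mu_{f_2}=c\,\mu_{f_1}$ on $\Omega$, for some $c>0$. Moreover, the graph of $\sigma$ lies on an irreducible algebraic curve which is preperiodic under $(f_1^a,f_2^b)$, for some $a,b\geq1$.
\end{maintheorem}

\begin{obs*}
Theorem \ref{thmA} settles the global problem completely. We do not settle the local problem when both maps have rotation domains, except in case (b).
\end{obs*}

The proofs build on several earlier ideas. As in \cite{LP97}, we shrink a disk by one map, enlarge it by the other, and apply Levin's finiteness theorem \cite{Lev90}. The points where this can be done are essentially the bi-conical points of \cite{JX23}. The passage from a local conjugacy to an algebraic curve follows Inou \cite{Ino11} and \cite{DFG23}. The main difficulty is to find suitable points without any assumption on the critical orbits. We show that it is enough to enlarge the disk in linear time (Sect. \ref{sect-main}), and we obtain this bound from the hyperbolic geometry of a basin (Sect. \ref{sect-basins}). Rotation domains are handled by studying the semigroup generated by the two associated inner functions (Sect. \ref{sect-thmA}).

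\section{Measures, symmetries and horseshoes}

\begin{notation*}
Disks, diameters and distances are spherical, unless stated otherwise. We write $2B$ for the disk concentric with $B$ and of twice its radius, and $d_V$ for the hyperbolic distance in a domain $V$. The length of a word $w$ is $|w|$, and its prefix of length $k$ is $w|k$. The letter $C$ denotes a constant, which may change from line to line.
\end{notation*}

\subsection{The measure of maximal entropy}
The probability measure $\mu_f$ has continuous local potentials, and satisfies $f^*\mu_f=\deg(f)\mu_f$ and $\mu_{f^n}=\mu_f$. Pulling back by a non-constant holomorphic map preserves the continuity of potentials.

\begin{lemma}{\bf (Measures with continuous potentials)}\label{lemma-measures}
\begin{enumerate}[label={\normalfont(\alph*)}]
\item Let $\kappa$ be a holomorphic self-map of degree $D\geq2$ of a compact Riemann surface. There is at most one probability measure $\nu$ with continuous local potentials such that $\kappa^*\nu=D\nu$.
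\item Given $f$ and a disk $B$, there are $\delta,C>0$ such that $\sigma^*\mu_f(B)\leq C$ for every holomorphic $\sigma\colon 2B\to\Chat$ with $\diam\sigma(2B)<\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
The difference of two measures as in (a) is $dd^cu$, with $u$ continuous and $u\circ\kappa-Du$ harmonic, hence constant. Since $u$ and $u\circ\kappa$ have the same oscillation, $u$ is constant.

In (b), $\sigma(2B)$ lies in one of finitely many disks on which $\mu_f$ has a bounded potential $u$. It suffices to integrate $dd^c(u\circ\sigma)$ against a fixed cut-off function.
\end{proof}

\subsection{Families of symmetries}
\begin{thm}{\bf (Finiteness of symmetries, {\normalfont\cite{Lev90}, see also \cite{LP97}})}\label{thm-levin}
Let $E$ be a non-smooth Julia set of a rational map, and let $B$ be a disk centered on $E$. A normal family of symmetries from $E$ to $E$, defined on $B$ and with no constant limit functions, is finite.
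\end{thm}

The same follows for symmetries from $E$ to another compact set, on any common domain. Indeed, if distinct symmetries $\sigma_k$ converge to a non-constant map $\sigma$, then $\sigma$ is a symmetry by Hurwitz's theorem. Near a point of $E$ where $\sigma'\neq0$, the maps $\sigma^{-1}\circ\sigma_k$ then contradict Theorem \ref{thm-levin}.

\subsection{Horseshoes on the boundary of a basin}
\begin{defi}{\bf (Horseshoe)}
A {\em horseshoe} for $f$ is a disk $B$ together with two different univalent inverse branches $F_1,F_2\colon 2B\to B$ of the same iterate of $f$. For a word $w=w_1\dots w_k$ in the letters $1,2$, we put $F_w\coloneqq F_{w_1}\circ\dots\circ F_{w_k}$.
\end{defi}

Different words of the same length give disjoint images, and $\diam F_w(2B)\to0$ as $|w|\to\infty$. The limit set is a Cantor set in $\J(f)$ which contains infinitely many periodic points. Every rational map has a horseshoe, for instance along a homoclinic orbit of a repelling periodic point.

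We need horseshoes which can be reached from inside a basin. We construct them with a geometric coding tree, as in \cite{PZ94}, and the count of inverse branches in \cite{Lyu83,FLM83}. Recall the following consequence of Koebe's theorem: if $V'\Subset V$ are domains and the maps $h_j$ are univalent on $V$, with pairwise disjoint images, then
\begin{equation}\label{eq-area}
\sum_j\big(\diam h_j(V')\big)^2\leq C(V,V').
\end{equation}

\begin{lemma}{\bf (Horseshoes rooted in a basin)}\label{lemma-horseshoe}
Let $U$ be an invariant basin of $f$. There are a horseshoe $(B,F_1,F_2)$ and a component $\Omega_0$ of $B\cap U$ such that $F_i(\Omega_0)\subset\Omega_0$, for $i=1,2$.
\end{lemma}
\begin{proof}
Let $d\geq2$ be the degree of $f|_U$. Choose $z_\emptyset\in U$ outside the closure of the critical orbits of $f|_U$, and not fixed. Join it to its preimages $z_1,\dots,z_d\in U$ by simple arcs $\gamma_1,\dots,\gamma_d\subset U$ which avoid that closure. For a word $w$ of length $k$ in $d$ letters, let the edge $e_w$ be the lift of $\gamma_{w_k}$ under $f^{k-1}$ that starts at $z_{w|k-1}$, and let $z_w$ be its endpoint. The points $z_w$ with $|w|=k$ are distinct, and $f(z_w)=z_{w_2\dots w_k}$. By \eqref{eq-area},
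\begin{equation}\label{eq-edges}
\sum_{|w|=k}(\diam e_w)^2\leq C.
\end{equation}
Thus, the mean of $\sum_{k>m}\diam e_{a|k}$ over all infinite words $a$ is at most $Cd^{-m/2}$.

Fix $l$ with $(2\deg f-2)\sum_{k\geq l}d^{-k}<1/10$, and let $Z$ be the set of critical values of $f^l$. The points $z_u$ accumulate only on $\J(f)$. If $c\in\J(f)$, the local degrees of all iterates at $c$ are bounded, say by $D$. So, for each $j$, a small enough disk about $c$ contains at most $Dd^{m-j}$ points $z_u$ with $|u|=m\geq j$. Hence there is $\rho>0$ such that, for large $m$, at least half of these points are at distance at least $4\rho$ from $Z$. Taking $m$ large, we can fix such a word $u$ for which the mean of $\sum_{k>m}\diam e_{a|k}$, over the words $a$ beginning with $u$, is less than $\rho/100$. Let $B\coloneqq D(z_u,\rho)$, and let $\Omega_0$ be the component of $B\cap U$ which contains $z_u$.

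Consider now the $d^{n-m}$ words $v$ of length $n$ which begin with $u$, for $n$ large. For at least $9/10$ of them, the edges from $z_u$ to $z_v$ have total diameter at most $\rho/10$. By \eqref{eq-edges}, the same holds for the $m$ edges from $z_v$ to $z_{vu}$, with a bounded number of exceptions. For the remaining words, $z_{vu}\in\Omega_0$ and $\dist(z_u,z_{vu})\leq\rho/5$.

The branch of $f^{-n}$ sending $z_u$ to $z_{vu}$ is univalent on $D(z_u,4\rho)$, unless, for some $k$ with $l\leq k<n$, the $k$-th pullback of this disk is univalent and contains a critical value of $f$. This pullback is determined by the last $k$ letters of $v$, and different univalent pullbacks are disjoint. So, for each $k$, at most $2\deg f-2$ suffixes are excluded. In total, this excludes a proportion at most $1/10+o(1)$ of the words $v$. By \eqref{eq-area}, all but boundedly many of the other branches map $2B$ to a set of diameter less than $\rho/5$.

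Any two of the surviving branches form a horseshoe. They preserve the Fatou set and send $z_u$ into $\Omega_0$, so they map $\Omega_0$ into itself.
\end{proof}

\section{The main construction: from linear expansion to algebraic curves}\label{sect-main}

In the proof of Theorem \ref{thmA} we will meet maps which preserve a Julia set, but are not yet known to have it as their own. Hence we work in the following setting.

\begin{setting}\label{setting}
For $i=1,2$, let $E_i$ be a non-smooth Julia set of some rational map. Let $f_i$ be a rational map of degree at least two with $f_i^{-1}(E_i)=E_i$, and put $\mu_i\coloneqq\mu_{f_i}$. Symmetries are understood to be from $E_1$ to $E_2$.
\end{setting}

Note that $\J(f_i)\subset E_i$, by Montel's theorem.

\begin{defi}{\bf (Rigid symmetry)}
A symmetry is {\em rigid} if its graph lies on an irreducible algebraic curve $Z\subset\Chat\times\Chat$ such that
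\begin{itemize}
\item $Z$ is preperiodic under $(f_1^a,f_2^b)$, for some $a,b\geq1$; and
\item the pullbacks of $\mu_1$ and $\mu_2$ to the normalization of $Z$ are proportional.
\end{itemize}
\end{defi}

A rigid symmetry $\sigma$ satisfies $\sigma^*\mu_2=c\mu_1$ on its whole domain, for some $c>0$.

\begin{lemma}{\bf (Rigidity along orbits)}\label{lemma-transfer}
In the Setting \ref{setting}, let $\sigma\colon\Omega\to\Chat$ be a symmetry, and let $F$ be a branch of $f_1^{-k}$ with values in $\Omega$. If $f_2^m\circ\sigma\circ F$ is rigid, so is $\sigma$.
\end{lemma}
\begin{proof}
Let $Z$ be the curve for $f_2^m\circ\sigma\circ F$. By the identity theorem, the graph of $\sigma$ lies on an irreducible component $Z_0$ of $(f_1^k,f_2^m)^{-1}(Z)$. The proportionality of the measures pulls back to $Z_0$. For large $N$,
\[(f_1^{aN},f_2^{bN})(Z_0)=(f_1^{aN-k},f_2^{bN-m})(Z).\]
This curve is preperiodic under $(f_1^a,f_2^b)$, since all these maps commute.
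\end{proof}

The next lemma is a version of Inou's theorem \cite{Ino11}. We include a proof adapted to our setting.

\begin{lemma}{\bf (Two conjugate branches)}\label{lemma-inou}
In the Setting \ref{setting}, let $F',F''\colon2B\to B$ be different branches of $f_1^{-a}$. Let $H$ be a symmetry on $2B$ such that, for some $b\geq1$,
\[f_2^b\circ H\circ F'=H=f_2^b\circ H\circ F''.\]
Then, $H$ is rigid.
\end{lemma}
\begin{proof}
Write $p_1\coloneqq f_1^a$ and $p_2\coloneqq f_2^b$. The fixed point of $F'$ is a repelling fixed point of $p_1$. Let $\lambda$ be its multiplier and $P_1\colon\CC\to\Chat$ its Poincar\'e function. The germ $P_2\coloneqq H\circ P_1$ satisfies $P_2(\lambda\zeta)=p_2(P_2(\zeta))$, so it extends meromorphically to $\CC$. By complete invariance, $P_1^{-1}(E_1)=P_2^{-1}(E_2)$.

Let $S$ be the normalization of the curve $(P_1,P_2)(\CC)$, that is, the Riemann surface whose points are the irreducible germs of curve parametrized by $(P_1,P_2)$. Let $\pi_1,\pi_2\colon S\to\Chat$ be the projections. Multiplication by $\lambda$ induces a holomorphic map $\kappa\colon S\to S$ with $\pi_i\circ\kappa=p_i\circ\pi_i$. Since $(p_1,p_2)$ has finite degree, the fibers of $\kappa$ have bounded cardinality.

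The germ of the graph of $H$ over any $z\in2B$ belongs to $S$, because it is the image under $(p_1,p_2)^k$ of the germ over $(F')^k(z)$. The germs over $F'(z)$ and $F''(z)$ are different and have the same image. Hence, $\kappa$ is not injective.

Since $S$ is a holomorphic image of $\CC$, it is compact, or isomorphic to $\CC$ or $\CC^*$. In the last two cases, $\kappa$ is rational by Picard's theorem, and has degree at least two. Near each puncture there is then a coordinate $t$ in which $\kappa^2(t)=t^D$, with $D\geq2$. The closed set $E'\coloneqq\pi_1^{-1}(E_1)=\pi_2^{-1}(E_2)$ is completely invariant under $\kappa$. So, in this punctured disk, it is invariant under multiplication by all roots of unity of order $D^n$, and hence under all rotations. If $E'$ met the punctured disk, small rotations, transported by $\pi_1$, would contradict Theorem \ref{thm-levin}. Therefore, $\pi_i$ omits $E_i$ near each puncture, and extends meromorphically by Picard's theorem.

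Adding the punctures, we may assume that $S$ is compact. Its image is an irreducible algebraic curve, invariant under $(p_1,p_2)$, which contains the graph of $H$. Moreover, $\deg p_1=\deg\kappa=\deg p_2$. By Lemma \ref{lemma-measures}(a), the measures $\pi_i^*\mu_i/\deg\pi_i$ coincide.
\end{proof}

Let $(B,F_1,F_2)$ be a horseshoe for $f_1$, and let $\sigma$ be a symmetry defined on $2B$. Given $\delta>0$, the {\em blow-up time} of a word $w$ is
\[\tau_\delta(w)\coloneqq\inf\big\{m\geq0\colon\diam f_2^m\big(\sigma(F_w(2B))\big)\geq\delta\big\}.\]

\begin{prop}{\bf (Linear blow-up implies rigidity)}\label{prop-criterion}
Assume that, for some $\delta>0$ and some $a\in\{1,2\}^{\mathbb N}$ which is not eventually periodic,
\[\liminf_{k\to\infty}\frac{\tau_\delta(a|k)}{k}<\infty.\]
Then, $\sigma$ is rigid.
\end{prop}
\begin{proof}
Let $L$ be a Lipschitz constant for $f_2$. Decreasing $\delta$, we may assume that $L\delta<1$. The times $\tau_k\coloneqq\tau_\delta(a|k)$ are non-decreasing, and positive for large $k$. By assumption, there is $C$ such that $\tau_{k+1}-\tau_k\leq C$ for infinitely many $k$. For those $k$, the symmetries
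\[H_k\coloneqq f_2^{\tau_k}\circ\sigma\circ F_{a|k}\]
satisfy $\diam H_k(2B)\leq L\delta$ and $\diam H_k(B)\geq\delta L^{-C}$. Hence, they form a normal family with no constant limit functions. By Theorem \ref{thm-levin}, there are $k_1<k_2<\dots$ for which all the $H_{k_i}$ are the same map $H$.

Write $a|k_{i+1}=(a|k_i)u_i$ and $b_i\coloneqq\tau_{k_{i+1}}-\tau_{k_i}$. Then,
\[f_2^{b_i}\circ H\circ F_{u_i}=H.\]
Here $b_i\geq1$, since $H$ is not constant and $F_{u_i}$ is a contraction. If all the words $u_i$ commuted, they would be powers of a single word, and $a$ would be eventually periodic. So $u_iu_j\neq u_ju_i$ for some $i,j$. These two words have the same length, and
\[f_2^{b_i+b_j}\circ H\circ F_{u_iu_j}=H=f_2^{b_i+b_j}\circ H\circ F_{u_ju_i}.\]
The result follows from Lemmas \ref{lemma-inou} and \ref{lemma-transfer}.
\end{proof}

\section{Basins of any connectivity}\label{sect-basins}

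A symmetry does not increase hyperbolic distances in the complement of the Julia set. We use this to verify the hypothesis of Proposition \ref{prop-criterion}.

\begin{prop}{\bf (Symmetries into a basin)}\label{prop-basin}
In the Setting \ref{setting}, let $(B,F_1,F_2)$ be a horseshoe for $f_1$, and let $\Omega_0$ be a component of $B\setminus E_1$ with $F_i(\Omega_0)\subset\Omega_0$, for $i=1,2$. Let $\sigma$ be a symmetry whose domain contains $2B$. Assume that an iterate of $f_2$ maps $\sigma(\Omega_0)$ into a basin $V$ of $f_2$, with $V\cap E_2=\emptyset$. Then, $\sigma$ is rigid.
\end{prop}

We start with some reductions. Replace $f_2$ by an iterate $f$ with $f(V)=V$. By Lemma \ref{lemma-transfer}, we may replace $\sigma$ by $f_2^m\circ\sigma\circ F_w$, for suitable $m$ and $w$. Thus, we assume that $\sigma$ is univalent on $2B$, with small image, and that $\sigma(\Omega_0)\subset V$. Put $\sigma_w\coloneqq\sigma\circ F_w$.

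Fix $z_*\in\Omega_0$ and paths $\alpha_i\subset\Omega_0$ from $z_*$ to $F_i(z_*)$. Consider the connected sets
\[T_L\coloneqq\bigcup_{|u|<L}F_u(\alpha_1\cup\alpha_2),\qquad T\coloneqq\bigcup_{L\geq1}T_L\subset\Omega_0.\]
Each $\sigma_w$ maps $\Omega_0$ into $V$. By the Schwarz--Pick lemma, all the sets $\sigma_w(\alpha_1\cup\alpha_2)$ have hyperbolic diameter in $V$ at most some $\ell$. In particular, the points $x_w\coloneqq\sigma_w(z_*)$ satisfy $d_V(x_w,x_{wi})\leq\ell$.

The set $\sigma_w(2B)$ contains $x_w$ and meets $E_2$. So, if $K\subset V$ is compact and $\delta\leq\dist(K,E_2)$,
\begin{equation}\label{eq-time}
f^N(x_w)\in K\quad\Longrightarrow\quad\tau_\delta(w)\leq N.
\end{equation}
It remains to bring $x_w$ to a fixed compact set in time $O(|w|)$. The inner function associated with $f|_V$ is elliptic or doubly parabolic \cite[Prop. 4.1]{FJ25}, and we treat the two cases separately.

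\subsection{Attracting basins}
Let $p\in V$ be the fixed point. Choose the universal covering map and the associated inner function with $\pi(0)=p$ and $g(0)=0$. Then $s\coloneqq|g'(0)|<1$, and the Schwarz--Pick lemma applied to $g(z)/z$ gives
\[|g(z)|\leq|z|\frac{|z|+s}{1+s|z|},\qquad\text{so}\qquad
\frac{1+|g(z)|}{1-|g(z)|}\leq\frac{1+|z|}{1-|z|}\left(1-\frac{2(1-s)|z|}{(1+|z|)^2}\right).\]
Given $x\in V$, apply this to a lift of $x$ closest to the origin. We get $c>0$ such that
\[d_V(f(x),p)\leq d_V(x,p)-c\qquad\text{whenever }d_V(x,p)\geq1.\]
Since $d_V(x_w,p)\leq C+\ell|w|$, the point $x_w$ enters the closed unit ball about $p$ in time $O(|w|)$. By \eqref{eq-time} and Proposition \ref{prop-criterion}, $\sigma$ is rigid.

\subsection{Parabolic basins}
Here the contraction is not uniform, and orbits slow down in a family of disjoint regions which play the role of horoballs. We choose branches of $T$ which never go deep into them.

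Let $\Phi\colon V\to\CC$ be a Fatou coordinate, so that $\Phi\circ f=\Phi+1$. Let $\mathcal P$ be a petal which $\Phi$ maps conformally onto a right half-plane. For $s>0$, put
\[M_s\coloneqq\CC\setminus\{\Re\zeta\leq s,\ |\Im\zeta|\leq s\}.\]
Fix $R$ so large that the following hold.
\begin{itemize}
\item $\Phi(\mathcal P)$ contains the half-plane $\{\Re\zeta>R-2\}$.
\item Every critical value $v$ of $f|_V$ satisfies $|\Phi(v)|<R$.
\item Every point in the orbit of such a value with $\Re\Phi>R-2$ lies in $\mathcal P$.
\end{itemize}
Pulling back by $f$, the inverse of $\Phi|_{\mathcal P}$ extends to a univalent map $\psi_0$ on $M_R-2$. The domain $\mathcal H\coloneqq\psi_0(M_R)$ is forward invariant and contains no critical value of $f|_V$. Its preimage in $V$ consists of $\psi_0(M_R-1)\supset\mathcal H$ and of further components, each mapped conformally onto $\mathcal H$. By the choice of $R$, the orbits of the critical values avoid these further components. So all their pullbacks in $V$ are univalent.

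We call {\em horoballs} the domain $\mathcal H$, the further components, and all the pullbacks of the latter. They are pairwise disjoint. Each one has the form $\psi(M_R)$, where $\psi$ is a univalent branch of $(\Phi+n)^{-1}$ for some $n\geq0$. Its {\em core} is $\psi(M_{R+2})$. Let $\mathcal G$ be the complement in $V$ of the union of the cores. Considering the first entry of an orbit into $\psi_0(M_{R+2})$, we see that every point of $\mathcal G$ has an iterate in the compact set
\[K\coloneqq\psi_0\big(\{R+1\leq\Re\zeta\leq R+2,\ |\Im\zeta|\leq R+2\}\big).\]

\begin{claim*}
For every $\ell'>0$ there is $L$ such that, if $d_V(x_w,\mathcal G)\leq\ell'$, then $\sigma_w(T_L)$ meets $\mathcal G$.
\end{claim*}
\begin{proof}
Assume the contrary. Then there are words $w_k$ with $d_V(x_{w_k},\mathcal G)\leq\ell'$ such that $\sigma_{w_k}(T_k)$ lies in a single core $\psi_k(M_{R+2})$. Put
\[\zeta_k\coloneqq\psi_k^{-1}(x_{w_k}),\qquad\chi_k\coloneqq\Phi\circ\sigma_{w_k}-\Phi(x_{w_k}),\]
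so that $\sigma_{w_k}=\psi_k(\chi_k+\zeta_k)$ on $T_k$. The function $\chi_k$ does not change if $\sigma_{w_k}$ is postcomposed with an iterate of $f$. Some iterate sends $x_{w_k}$ into a fixed compact subset of $V$. By the Schwarz--Pick lemma, the functions $\chi_k$ are locally uniformly bounded on $\Omega_0$.

Passing to a subsequence, we may assume the following.
\begin{itemize}
\item $\chi_k\to\chi$ on $\Omega_0$.
\item For suitable M\"obius maps $A_k$, the maps $A_k\circ\sigma_{w_k}$ converge to a univalent map $\sigma_\infty$ on $2B$, by Koebe's theorem.
\item The domains $M_R-\zeta_k$ converge, in the sense of Carath\'eodory with base point $0$, to a domain $M$. It is the plane, a half-plane, or the complement of a half-strip.
\item The univalent maps $A_k\circ\psi_k(\,\cdot+\zeta_k)$ converge to a map $\theta$ on $M$. Indeed, they omit the sets $A_k(\sigma_{w_k}(E_1\cap2B))$, so Montel's theorem applies.
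\end{itemize}
The set $\chi(T)$ lies in $M$, at Euclidean distance at least $2$ from $\partial M\cap\CC$, and $\theta\circ\chi=\sigma_\infty$ on $T$. So $\theta$ is not constant. By Hurwitz's theorem, it is univalent and omits $\sigma_\infty(E_1\cap2B)$. In particular, $M\neq\CC$, and $M$ is a Jordan domain in $\Chat$.

Take two paths in $T$ which converge to different points $y_1,y_2$ of the limit set of the horseshoe. Along them, $\theta\circ\chi$ tends to the omitted values $\sigma_\infty(y_1)\neq\sigma_\infty(y_2)$. Hence $\chi$ leaves every compact subset of $M$, and therefore tends to $\infty$. Thus, $\theta$ has two different asymptotic values at the same boundary point of $M$. This contradicts the Lehto--Virtanen theorem \cite[Sect. 4.1]{Pom92}.
\end{proof}

Say that $w$ is {\em good} if $d_V(x_w,\mathcal G)\leq\ell$. By the claim, good words exist. Applying it with $\ell'=2\ell$, we see that for every good $w$ and each $i\in\{1,2\}$, there is a good word beginning with $wi$, of length at most $|w|+L+1$. Hence, uncountably many sequences $a$ have good prefixes with gaps at most $L+1$. Fix one which is not eventually periodic.

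Let $K'$ be the closed hyperbolic $\ell$-neighbourhood of $K$. For each good $w$, there is $N(w)$ with $f^{N(w)}(x_w)\in K'$. If $w'$ is the next good prefix of $a$, then $f^{N(w)}(x_{w'})$ lies in the closed $(L+1)\ell$-neighbourhood $K''$ of $K'$. The iterates tend to the parabolic point uniformly on $K''$, so $f^n(K'')\cap K'=\emptyset$ for $n>C$. Therefore, $N(w')\leq N(w)+C$, and $N(w)=O(|w|)$ along the good prefixes of $a$. By \eqref{eq-time} and Proposition \ref{prop-criterion}, $\sigma$ is rigid. This ends the proof of Proposition \ref{prop-basin}.\hfill$\square$

\section{Maps with the same Julia set. Theorem \ref{thmA}}\label{sect-thmA}

\subsection{The center of a Siegel disk}
We first exclude the one configuration in which neither a basin nor a commutation relation is available.

\begin{prop}{\bf (Centers are preserved)}\label{prop-center}
Let $\Delta$ be an invariant Siegel disk of $f$, and assume that $\J\coloneqq\J(f)$ is not smooth. Let $G$ be a rational map of degree at least two, with $G^{-1}(\J)=\J$, which maps $\Delta$ conformally onto itself. Then, $G$ fixes the center of $\Delta$.
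\end{prop}
\begin{proof}
Place $\infty$ in another component of $f^{-1}(\Delta)$, so that $\Delta$ is bounded. Let $\varphi\colon\DD\to\Delta$ be a Riemann map sending $0$ to the center. Let $\Sigma$ be the semigroup generated by $f$ and $G$. The inner function $\widetilde W\coloneqq\varphi^{-1}\circ W\circ\varphi$ associated with any $W\in\Sigma$ is a M\"obius transformation, and $\widetilde f$ is an irrational rotation. Assume that $\widetilde G(0)\neq0$.

\smallskip
\noindent{\em Step 1: there are $A\in\Sigma$ and a disk $D$ centered on $\partial\Delta$ with $A(D)\Subset D$.} In this step we use the Euclidean metric.

Some rotation of $\widetilde G$ is hyperbolic. This is an open condition, so some $Q=f^k\circ G$ has $\widetilde Q$ hyperbolic. Let $\xi_+$ and $\xi_-$ be its attracting and repelling fixed points, and choose $s$ with $\widetilde f^s(\xi_+)\neq\xi_\pm$. Put $W_1\coloneqq Q^N$ and $W_2\coloneqq f^s\circ Q^N$. For large $N$, the maps $\widetilde W_1$ and $\widetilde W_2$ send the complement of a small neighbourhood of $\xi_-$ into disjoint subsets of itself. Hence, the points
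\[v_w\coloneqq\widetilde W_{w_1}\circ\dots\circ\widetilde W_{w_k}(0),\qquad|w|=k,\]
are centers of disjoint hyperbolic disks of a fixed radius. Moreover, $d_\DD(v_w,v_{wi})\leq C$.

Let $r(z)\coloneqq|\varphi'(z)|(1-|z|^2)$, so that $|W'(\varphi(z))|=r(\widetilde Wz)/r(z)$ for $W\in\Sigma$. For $c\in\CC\setminus\Delta$, both $\varphi$ and $\log(\varphi-c)$ are univalent. Koebe's theorem and a comparison of areas give, for $k\geq1$,
\begin{equation}\label{eq-koebe}
\sum_{|w|=k}r(v_w)^2\leq C,\qquad\sum_{|w|=k}\frac{r(v_w)^2}{|\varphi(v_w)-c|^2}\leq Ck.
\end{equation}
For the second bound, note that the images of the disks above stay at distance at least $C^{-k}$ from $\partial\Delta$. The integral of $|z-c|^{-2}$ over them is therefore $O(k)$.

Let $(a_n)_{n\in\mathbb Z}$ be independent random letters, uniformly distributed in $\{1,2\}$, and put
\[y_n^k\coloneqq\varphi(v_{a_na_{n-1}\dots a_{n-k+1}}).\]
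By \eqref{eq-koebe} and Koebe's theorem, the increments in $k$ of $y_n^k$ and of $\log|y_n^k-c|$ have mean absolute value $O(\sqrt k\,2^{-k/2})$. Thus, $y_n^k$ converges almost surely to a point $y_n\in\partial\Delta$, and $\log|y_n^k-c|$ converges in $L^1$. The process $(a_n,y_n)_n$ is stationary and ergodic, and $y_{n+1}=W_{a_{n+1}}(y_n)$.

The zeros and poles of $W_i'$ lie outside $\Delta$. So, writing $m_k$ for the mean of $\log r(v_w)$ over $|w|=k$, we have
\[\mathbb E\log|W_{a_1}'(y_0)|=\lim_k\mathbb E\log|W'_{a_1}(y_0^k)|=\lim_k(m_{k+1}-m_k)=\lim_k\frac{m_k}{k}\leq-\frac{\log2}{2}.\]
The last step uses \eqref{eq-koebe} and Jensen's inequality. Choose $\varepsilon>0$ with $\mathbb E\log(|W_{a_1}'(y_0)|+\varepsilon)<0$. By Birkhoff's theorem and Poincar\'e recurrence, there is a realization for which
\[\Pi_n\coloneqq\prod_{j=1}^n\big(|W'_{a_j}(y_{j-1})|+\varepsilon\big)\longrightarrow0,\]
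and $y_0$ is an accumulation point of $(y_n)_{n\geq1}$.

Let $\eta>0$ be such that $|W_i'(y')|\leq|W_i'(y)|+\varepsilon$ whenever $y\in\partial\Delta$ and $|y'-y|\leq\eta$. Let $\rho\coloneqq\eta/\sup_{n\geq0}\Pi_n$, where $\Pi_0\coloneqq1$, and let $D\coloneqq D(y_0,\rho)$. By induction, $W_{a_n}\circ\dots\circ W_{a_1}$ maps $D$ into $D(y_n,\rho\Pi_n)$. For a suitable $n$, this composition is the required map $A$.

\smallskip
\noindent{\em Step 2: returning to a compact set.} If $z$ is close to $\partial\DD$ and its argument is close to that of $\widetilde G^{-1}(0)$, then
\[d_\DD(\widetilde G(z),0)\leq d_\DD(z,0)-\tfrac12d_\DD(0,\widetilde G^{-1}(0)).\]
A bounded number of iterates of $\widetilde f$ brings any argument to that range. Hence there is a compact set $K\subset\Delta$ such that any $x\in\Delta$ is mapped into $K$ by a composition of at most $C\,d_\Delta(x,\varphi(0))$ maps, each equal to $f$ or $G$.

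\smallskip
\noindent{\em Step 3: too many symmetries.} Let $L$ be a Lipschitz constant for $f$ and $G$. Fix $\delta>0$ with $\delta\leq\dist(K,\J)$ and $L\delta<1$, and a point $x\in D\cap\Delta$. Since $d_\Delta(A^k(x),x)=O(k)$, there are $c_1,\dots,c_n\in\{f,G\}$, with $n\leq C_1k$, such that $c_n\circ\dots\circ c_1(A^k(x))\in K$. Here $C_1$ does not depend on $k$.

For $0\leq j\leq k$, let $t_j$ be the least $i$ such that $\diam c_i\circ\dots\circ c_1(A^j(D))\geq\delta$. The sets $A^j(D)$ are nested, shrink to a point, and meet $\J$. Thus, $t_0\leq\dots\leq t_k\leq C_1k$. For large $k$, there is $j\in[k/2,k)$ with $t_j\geq1$ and $t_{j+1}-t_j\leq3C_1$. The rational map
\[H_k\coloneqq c_{t_j}\circ\dots\circ c_1\circ A^j\]
is a symmetry of $\J$, and satisfies $\diam H_k(D)\leq L\delta$ and $\diam H_k(A(D))\geq\delta L^{-3C_1}$. By Theorem \ref{thm-levin}, there are only finitely many different maps $H_k$. This is a contradiction, since $\deg H_k\geq2^{k/2}$.
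\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
Replacing $f$ by an iterate, we assume that its periodic Fatou components are invariant. There is at least one, since $\J\neq\Chat$. The map $h$ sends each Fatou component of $f$ properly onto another one. Choose $j\geq1$ so that $f^j\circ h$ maps the finite set of invariant components into itself. Then there are an invariant component $U$ and an even $q$ such that
\[G\coloneqq(f^j\circ h)^q\]
maps $U$ onto itself. If $U$ is a Herman ring, we double $q$ if necessary, so that $G|_U$ is the square of a proper self-map of $U$.

It is enough to prove that
\begin{equation}\label{eq-goal}
G^*\mu_f\text{ is proportional to }\mu_f.
\end{equation}
Indeed, Lemma \ref{lemma-measures}(a) then gives $\mu_f=\mu_G=\mu_{f^j\circ h}$. Since $(f^j\circ h)^*\mu_f=(\deg f)^j\,h^*\mu_f$, we obtain $h^*\mu_f=\deg(h)\mu_f$. The last assertion of the theorem follows from the same lemma.

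Note that \eqref{eq-goal} holds if $f$ and $G$ commute on $U$. In that case they commute everywhere, so $f^*(G^*\mu_f)=\deg(f)\,G^*\mu_f$, and Lemma \ref{lemma-measures}(a) applies. We now distinguish cases according to the type of $U$.

\begin{enumerate}[label={(\alph*)},leftmargin=*]
\item {\em $U$ is a basin of $f$.} Take the horseshoe given by Lemma \ref{lemma-horseshoe}, and apply Proposition \ref{prop-basin} with $f_1=f_2=f$, $E_1=E_2=\J$ and $\sigma=G$. We get that $G$ is rigid, which gives \eqref{eq-goal}.

\item {\em $U$ is a Herman ring.} A proper self-map of an annulus of finite modulus is an automorphism, and its square is a rotation. Thus, $f$ and $G$ commute on $U$.

\item {\em $U$ is a Siegel disk, and $G|_U$ is univalent.} By Proposition \ref{prop-center}, both associated inner functions are rotations about the same point. Again, $f$ and $G$ commute on $U$.

\item {\em $U$ is a Siegel disk, and $G|_U$ is not univalent.} The inner functions associated with $f$ and $G$ are an irrational rotation and a finite Blaschke product $g$ of degree at least two. Consider the compact set
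\[\Theta\coloneqq\{\xi/g(\xi)\colon\xi\in\partial\DD,\ |g'(\xi)|\leq1\}.\]
The derivative of the argument of $\xi/g(\xi)$ along the circle is $1-|g'(\xi)|$, and $g'$ does not vanish there. So $\Theta$ has length less than $2\pi$. If $e^{i\alpha}\notin\Theta$, then $e^{i\alpha}g$ has no fixed point on $\partial\DD$ with derivative at most one. By the Denjoy--Wolff theorem, it has an attracting fixed point in $\DD$.

Hence, for some $k\geq0$, the map $W\coloneqq f^k\circ G$ has an attracting fixed point in $U$. Its immediate basin contains $U$, and cannot meet the closed invariant set $\J$. So it equals $U$. Apply Lemma \ref{lemma-horseshoe} to $W$, and Proposition \ref{prop-basin} with $f_1=f_2=W$, $E_1=E_2=\J$ and $\sigma=f$. We get that $f^*\mu_W$ is proportional to $\mu_W$, so $\mu_W=\mu_f$. Then $W^*\mu_f=(\deg f)^k\,G^*\mu_f$ is proportional to $\mu_f$, and \eqref{eq-goal} follows.
\end{enumerate}
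This proves Theorem \ref{thmA}.\hfill$\square$

\section{Local symmetries. Theorem \ref{thmB}}

We work in the Setting \ref{setting} with $E_i=\J(f_i)$, and we have to show that $\sigma$ is rigid. First we note that any horseshoe can be moved into the domain of $\sigma$.

\begin{lemma}{\bf (Moving a horseshoe)}\label{lemma-move}
Let $(B,F_1,F_2)$ be a horseshoe for $f_1$, and let $\sigma\colon\Omega\to\Chat$ be a symmetry. There is an inverse branch $F\colon2B\to\Omega$ of an iterate of $f_1$ such that $\sigma\circ F$ is univalent.
\end{lemma}
\begin{proof}
Only finitely many periodic points lie on critical orbits. So the limit set of the horseshoe contains a periodic point $x$ which does not. The iterated preimages of $x$ are dense in $\J(f_1)$, so one of them, say $x'$, lies in $\Omega$ and is not critical for $\sigma$. Compose the inverse branch sending $x$ to $x'$ with a map $F_w$, where $w$ is long and $x\in F_w(2B)$.
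\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
In case (b), take the horseshoe given by Lemma \ref{lemma-horseshoe} for the basin of infinity of $f_1$, and let $F$ be as in Lemma \ref{lemma-move}. This basin is completely invariant, so $\sigma\circ F$ maps $\Omega_0$ into the basin of infinity of $f_2$. Proposition \ref{prop-basin} and Lemma \ref{lemma-transfer} show that $\sigma$ is rigid.

In case (a), we may assume that $f_2$ has no rotation domains. Otherwise, we replace $\sigma$ by a local inverse near a point of $\J(f_2)$. Then every Fatou component of $f_2$ is eventually mapped to a basin, and there is at least one basin. By Lemmas \ref{lemma-horseshoe}, \ref{lemma-move} and \ref{lemma-transfer}, together with Proposition \ref{prop-basin}, every symmetry from $\J(f_2)$ to itself is rigid. In particular, every such symmetry multiplies $\mu_2$ by a positive constant.

Now take any horseshoe $(B,F_1,F_2)$ for $f_1$. By Lemmas \ref{lemma-move} and \ref{lemma-transfer}, we may assume that $\sigma$ is defined and univalent on $2B$. The maps $\sigma\circ F_i\circ\sigma^{-1}$ are symmetries from $\J(f_2)$ to itself. Hence $\nu\coloneqq\sigma^*\mu_2$ satisfies $F_i^*\nu=c_i\nu$, with $c_i>0$. Also $\nu(B)>0$, since $B$ meets $\J(f_1)$.

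Let $\delta$ and $C$ be given by Lemma \ref{lemma-measures}(b) for $f_2$. If $m<\tau_\delta(w)$, then
\[(\deg f_2)^m\min(c_1,c_2)^{|w|}\,\nu(B)\leq(f_2^m\circ\sigma\circ F_w)^*\mu_2(B)\leq C.\]
Therefore, $\tau_\delta(w)=O(|w|)$, and $\sigma$ is rigid by Proposition \ref{prop-criterion}.
\end{proof}

\end{document}
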